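# Witten's Formula for Families of Algebraic Surfaces and Relations among Kappa Classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\to B$ be a smooth projective family of complex surfaces with $p_g>0$. Integration over the relative moduli stacks of semistable sheaves of rank two gives classes in the Chow ring of $B$. We compute all of them in codimension less than $p_g$, in terms of the relative Seiberg–Witten classes and universal power series. This is Witten's formula for families. The same argument gives relations between the kappa classes and the loci of surfaces with a reducible canonical curve. They begin in codimension $(K^2-\chi+4)/5$ and have the shape of the Faber–Zagier relations for curves.

## 1 Introduction

### 1.1 Problems

#### 1.1.1 Donaldson classes of a family

Let $B$ be a smooth connected quasi-projective variety over $\mathbb C$. Let $\pi:X\to B$ be a smooth projective family of connected surfaces with $p_g>0$, and let $H$ be relatively ample. Write $K$ and $c$ for the Chern classes of $\Omega_{X/B}$. On a fibre, $(\ ,\ )$ is the intersection pairing and $\chi=\chi(\mathcal O)$. Products are taken over $B$, and Chow groups have rational coefficients, extended to $\mathbb C$ when needed.

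Fix a line bundle $L$ on $X$ and an integer $n$. Let $M$ be the relative stack of $H$-semistable sheaves $E$ of rank two with $c_2=n$ and an isomorphism $\det E\simeq L$. Its relative expected dimension is $\mathrm{vd}=4n-(L,L)-3\chi$. For the universal sheaf $\mathcal E$, put $\mathrm{ch}_j=\mathrm{ch}_j(\mathcal E\otimes L^{-1/2})$.

Let $J=(j_1,\dots,j_\ell)$ with $j_i\ge2$, and let $\mathrm{ch}_J$ be the product of the $\mathrm{ch}_{j_i}$, taken on the respective factors of $X^\ell$. The *Donaldson class* is
$$D_J=\mathrm{pr}_*\bigl(\mathrm{ch}_J\cap[M\times X^\ell]^{\rm vir}\bigr)\in A^{|J|-\mathrm{vd}}(X^\ell),\qquad |J|=\textstyle\sum j_i .$$
If there are strictly semistable sheaves, it is defined through Bradlow pairs, following Mochizuki [M] (see §2.1). Every descendent integral over the fibres of $M\to B$ is obtained by multiplying some $D_J$ with a class on $X^\ell$ and pushing forward.

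**Problem 1.1.** Express $D_J$ in terms of the Seiberg–Witten invariants of the family.

**Problem 1.2.** Find relations among the classes $\kappa_{a,b}=\pi_*(K^ac^b)$.

#### 1.1.2 Motivation of the study

For a single surface, Problem 1.1 is Witten's conjecture [W]. Mochizuki reduced the invariants to integrals over Hilbert schemes of points, and Göttsche–Nakajima–Yoshioka [GNY] deduced the conjecture from his formula. Invariants of families were proposed by Donaldson [D]. Cushing–Moore–Roček–Saxena [CMRS] ask whether Witten's formula extends to them. For one surface only four coefficients of Nekrasov's free energy are needed, and they are known in closed form. Families involve all of its coefficients.

Problem 1.2 was posed for arbitrary surfaces by Marian–Oprea–Pandharipande [MOP]. For curves one has the Faber–Zagier relations, proved in [PP]. For K3 surfaces, see [PY].

We work in codimension less than $p_g$ on $B$. This is real codimension less than $b^+-1$, the range in which gauge theory for families has no chambers. Let $\bar A(X^\ell)$ be the quotient of $A^*(X^\ell)$ by the classes supported over closed subsets of $B$ of codimension at least $p_g$. Thus $\bar A(B)=A^{<p_g}(B)$.

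### 1.2 Witten's formula for families

Let $\mathrm{Div}_\beta$ be a connected component of the relative Hilbert scheme of effective divisors, and let $\mathcal D$ be the class of the universal divisor. The virtual class of $\mathrm{Div}_\beta$ has relative dimension $d(\beta)=(\beta,\beta-K)/2$; see [DKO] for the case of one surface. For a class $\Xi$ on $\mathrm{Div}_\beta\times X^\ell$, put
$$\langle\Xi\rangle_\beta=\mathrm{pr}_*\bigl(\Xi\cap[\mathrm{Div}_\beta\times X^\ell]^{\rm vir}\bigr)\in\bar A(X^\ell).$$
These are the Seiberg–Witten classes of the family. Only finitely many $\beta$ contribute (Lemma 2.2).

In §3.3 we define universal series $C^\flat_J\in\mathbb Q[[x,K,c]]$ by an explicit recursion. The variables have degrees $1,1,2$, and a superscript $(d)$ denotes the part of degree $d$. With $\bar x=x-K/2$,
$$C^\flat_{(2)}=-2+2\bar x-\frac{4\bar x^2+K^2+2c}{32}-\frac{\bar x(4\bar x^2+3K^2+2c)}{512}+\cdots,\qquad C^\flat_{(2,2)}=1-\frac{\bar x}2+\cdots.$$
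Define
$$F=\sum_{d\ge3}\frac4{d-2}\,C_{(2)}^{\flat\,(d)},\qquad \mathbf C^\flat_J=\sum_{\mathcal P}\prod_{I\in\mathcal P}\Delta_{I*}C^\flat_{J_I}.$$
Here $\mathcal P$ runs over the set partitions of $\{1,\dots,\ell\}$, $J_I=(j_i)_{i\in I}$, and $\Delta_I:X\to X^I$ is the small diagonal. Inside $\langle\ \rangle_\beta$ we always substitute $x=\mathcal D$.

**Theorem 1.3.** In $\bar A(X^\ell)$, the class $D_J$ is the component of codimension $|J|-\mathrm{vd}$ of
$$2^{1+(K,K)-\chi}\sum_\beta(-1)^{(L,\beta)}(-32)^{d(\beta)}\bigl\langle e^{\pi_*F}\,\mathbf C^\flat_J\bigr\rangle_\beta .$$

In particular, $D_J$ is independent of $H$ in this range.

Suppose that $B$ is a point and $H^1(\mathcal O)=0$. Then only the $\beta$ with $d(\beta)=0$ contribute, and $F$ drops out. The Donaldson polynomial in a divisor $\alpha$ becomes the part of degree $\mathrm{vd}$ of
$$2^{1+(K,K)-\chi}\,e^{(\alpha,\alpha)/2}\sum_\beta(-1)^{(L,\beta)}\,\mathrm{SW}(\beta)\,e^{(K-2\beta,\alpha)} .$$
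This is Witten's formula, with a factor $1/2$ coming from the automorphism $-1$ of the objects of $M$.

### 1.3 Relations in the Chow ring of the base

In §3.5 we define polynomials $v_d\in\mathbb Q[x,K,c]$ of degree $d$ by a recursion on the nodal cubic $\eta^2=z(z-\frac14)^2$. The first ones are
$$v_0=\tfrac1{864},\quad v_1=\bar x,\quad v_2=30\bar x^2+\tfrac72K^2-c,\quad v_3=-15\bar x(188\bar x^2+77K^2-34c).$$
Put
$$G(g)=\frac{v_2}{48}\log g+\sum_{d\ne2}\frac{v_d}{60(2-d)}\,g^{5(2-d)/4}.$$
By Noether's formula, the logarithmic term contributes the factor $g^{((K,K)-\chi+5d(\beta))/4}$ to $e^{\pi_*G}$. Let $\alpha=\sum\lambda_i\alpha_i$, where the $\alpha_i\in A^{>0}(X)$ are homogeneous and the $\lambda_i$ are formal variables.

**Theorem 1.4.** The series
$$\sum_\beta(-1)^{(\beta,K)+d(\beta)}\bigl\langle e^{\pi_*G(g+\alpha)}\bigr\rangle_\beta\in A^{<p_g}(B)[g^{\pm1/4}][[\lambda]]$$
contains no negative integral power of $g$.

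For regular surfaces, the terms other than $\beta=0,K$ come from reducible canonical curves. When there are none, only kappa classes remain.

**Corollary 1.5.** Assume that the fibres have $H^1(\mathcal O)=0$, and let $k<p_g$. Assume also that $(D,D')>2k$ whenever a canonical divisor on a fibre is the sum of nonzero effective divisors $D,D'$. Then the codimension $k$ part of $e^{\pi_*G(g+\alpha)}|_{x=0}$ contains no negative integral power of $g$. In particular,
$$\Bigl[\exp\sum_{d\ge3}\frac{\pi_*v_d(0,K,c)}{60(2-d)}\Bigr]_k=0\qquad\text{if}\quad 5k-\bigl((K,K)-\chi+4\bigr)\in\{0,4,8,\dots\}.$$

The exponent begins with $(17\kappa_{1,1}-62\kappa_{3,0})/4$, so the left side is a nonzero polynomial in the kappa classes. The simplest Faber–Zagier relations in genus $\gamma$ have the same form, with the condition $3k-(\gamma+1)\in\{0,2,4,\dots\}$.

**Remark 1.6.** The constants can be tested on a Lefschetz pencil of quintics, where $\kappa_{3,0}=16$, $\kappa_{1,1}=96$, and there are $256$ nodes. Take $\alpha=\lambda K$, and consider $48$ times the coefficient of $\lambda g^{-1}$.

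The term $\beta=0$ gives $(398\kappa_{3,0}-93\kappa_{1,1})/8=-320$. Each node becomes a $(-2)$-curve after a double base change, and gives $\frac12\cdot\frac52$. The sum is zero, and the classes $K-\beta$ repeat these terms. The resolved family is not projective, so this is a numerical check only.

### 1.4 Outline of the paper

Section 2 gives Mochizuki's transition formula over a base. In §3 we express its terms through a local series. We solve for that series to all orders, and continue it analytically in a coordinate $y$. The continuation is singular only at $y=0,\frac13,1$.

Section 4 contains the main step. The individual terms are multivalued, but we prove that their sum is rational and has no residues at $y=\frac13$. The geometric input is the Bogomolov inequality, applied to all twists $E(hH)$ at once. In §5, Theorem 1.3 is obtained at $y=1$ and Theorem 1.4 at $y=\frac13$.

### 1.5 Some remarks

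The $y$-line and the use of the residue theorem on it are due to [GNY]. The idea that regularity at the superconformal point $y=\frac13$ forces sum rules is due to Mariño–Moore–Peradze [MMP]. In codimension zero, Theorem 1.4 gives sum rules of their kind.

Our loop equation is Nekrasov's [N], and its solution resembles the refined topological recursion [O]. In physical terms, $F$ corresponds to the $SU(2)$ free energy at the monopole point. The series $G$ corresponds to the Argyres–Douglas free energy associated with Painlevé I; see [BLMST, BST]. We neither use nor prove these identifications.

We treat rank two and algebraic families. We do not compare our classes with gauge-theoretic invariants of smooth families. We also do not compute the corrections in codimension at least $p_g$.

## 2 Transition Formula for Families

### 2.1 Statement and proof

Let $P(L,n)$ be the relative stack of pairs $(E,\mathcal M\to E)$ that are $\delta$-stable for small $\delta>0$. Here $E$ has the invariants of §1.1.1, and $\mathcal M$ is a line. Put $\omega=-c_1(\mathcal M)$. The sheaf $E$ in such a pair is semistable. Set
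$$\chi_L=2\chi+\tfrac12(L,L-K),\qquad L_h=L+2hH,\qquad n_h=n+h(L,H)+h^2(H,H),$$
and $N_h=h(L-K,H)+h^2(H,H)$. Then $\chi_h:=\chi(E(hH))=\chi_L-n+N_h$.

For $h\gg0$, we define $D_J$ as the push-forward of $\mathrm{ch}_J\,\omega^{\chi_h-1}$ from the virtual class of $P(L_h,n_h)\times X^\ell$. If every semistable sheaf is stable, then $P(L_h,n_h)\to M$ is a projective bundle, and this agrees with §1.1.1. In general, the independence of $h$ in $\bar A$ is part of Theorem 1.3.

Let $s$ be an equivariant parameter. Over $\mathrm{Div}_\beta\times X^{[n_1]}\times X^{[n_2]}$, with universal ideal sheaves $\mathcal I_1,\mathcal I_2$, put
$$E_1=\mathcal I_1(\mathcal D)e^{s},\qquad E_2=\mathcal I_2(L-\mathcal D)e^{-s},$$
$$\mathfrak N=-R\mathcal Hom_\pi(E_1,E_2)-R\mathcal Hom_\pi(E_2,E_1)+R\pi_*(E_2e^{-s}),\qquad \mathfrak e=\frac{\mathrm{Eu}(\mathcal O(\mathcal D)^{[n_1]})}{\mathrm{Eu}(\mathfrak N)} .$$

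**Proposition 2.1.** For $j\ge0$, we have in $A^*(X^\ell)$
$$\mathrm{pr}_*\bigl(\mathrm{ch}_J\,\omega^j\cap[P(L,n)\times X^\ell]^{\rm vir}\bigr)=(-1)^j[s^{-j-1}]\sum\mathrm{pr}_*\bigl(\mathrm{ch}_J(E_1\oplus E_2)\,\mathfrak e\bigr).$$
On the right, the push-forward uses the virtual class of $\mathrm{Div}_\beta$. The sum runs over the $(\beta,n_1,n_2)$ such that $n_1+n_2+(\beta,L-\beta)=n$ and the Hilbert polynomial of $E_1$ is smaller than that of $E_2$.

**Proof.** For one surface this is the sum of the transition formulas of [M, §7.2.1] over all critical $\delta$. We check that each step works over $B$.

The pairs that are semistable for some $\delta$ form a bounded family. There are finitely many critical values, and no semistable pairs for large $\delta$. The Quot schemes and Gieseker spaces of [M, §4] are projective over $B$, and their GIT quotients commute with base change in characteristic zero. The valuative argument given there applies to a discrete valuation ring mapping to $B$. Hence the stacks of $\delta$-stable pairs for noncritical $\delta$, and the master spaces joining them, are Deligne–Mumford and proper over $B$.

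These stacks have derived enhancements. The first are open in the derived stack of pairs with fixed determinant, and the master spaces are open in a $\mathbb P^1$-bundle over it. The relative cotangent complexes commute with base change. Their perfectness can therefore be checked on fibres, where it is proved in [M, §6.1].

The fixed locus of a master space consists of the two adjacent moduli stacks and the split pairs. The finite covers describing the split components, and their degrees, are as in [M, §4.7.1]. Up to these covers, a derived split component is the product of $X^{[n_2]}$ and the derived stack of rank one pairs $\mathcal O\to E_1$, since $\det E_2$ is determined by $\det E_1$. The latter stack is the derived zero locus of the tautological section of $\mathcal O(\mathcal D)^{[n_1]}$ on $\mathrm{Div}_\beta\times X^{[n_1]}$. The moving part of the tangent complex is $\mathfrak N$.

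Virtual localization [GP] holds in Chow groups. We push it forward to $X^\ell$, take the residue in the equivariant parameter, and sum over the critical values. ∎

### 2.2 Divisors of large degree

**Lemma 2.2.** If $H^2(\mathcal O(D))=0$ for every $D\in\mathrm{Div}_\beta$, then $\langle\ \rangle_\beta=0$. Hence only the finite set $\mathfrak B$ of components with $(\beta,H)\le(K,H)$ and $d(\beta)\ge-\dim B$ can contribute.

**Proof.** Let $Q$ be the quotient of the derived relative Picard scheme by the abelian scheme $\mathrm{Pic}^0(X/B)$. Its relative tangent complex is $R^2\pi_*\mathcal O[-1]$, so its virtual class has dimension $\dim B-p_g$. The hypothesis makes $\mathrm{Div}_\beta\to Q$ quasi-smooth. By [Ma], $[\mathrm{Div}_\beta]^{\rm vir}$ is the virtual pull-back of $[Q]^{\rm vir}$. It is therefore supported over a closed subset of codimension at least $p_g$.

If $(\beta,H)>(K,H)$, the hypothesis holds by Serre duality. If $d(\beta)<-\dim B$, the virtual class has negative dimension. For $\beta\in\mathfrak B$, the number $(\beta,K)$ is bounded because $\beta$ is effective of bounded degree. Then $(\beta,\beta)$ is bounded below by the condition on $d(\beta)$, and above by the Hodge index theorem. So finitely many Hilbert polynomials occur. ∎

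## 3 The Local Series

### 3.1 Reduction to the local series

Let $m,x,\varepsilon_1,\varepsilon_2,q$ be variables. Put $K=\varepsilon_1+\varepsilon_2$, $c=\varepsilon_1\varepsilon_2$ and $a=m+x$. For a pair of partitions $\mu$, give the box $(i,j)$ the weight $\xi=\pm a+(i-1)\varepsilon_1+(j-1)\varepsilon_2$, with the sign $+$ for the first partition. Define
$$\mathrm{ch}(\mu)=e^a+e^{-a}-(1-e^{\varepsilon_1})(1-e^{\varepsilon_2})\sum e^\xi,\qquad \mathsf w_\mu=q^{|\mu|}\frac{\prod(\xi-m)}{\mathrm{Eu}(T_\mu)} .$$
Here $T_\mu$ is the tangent space to the moduli space of framed rank two sheaves on $\mathbb P^2$. Let $\mathrm{Cum}$ denote joint cumulants for the normalized weights $\mathsf w_\mu$. Put
$$C_J=c^{1-\ell}\,\mathrm{Cum}(\mathrm{ch}_{j_1},\dots,\mathrm{ch}_{j_\ell}),\qquad u=C_{(2)},$$
expanded in $1/m$. Write $\theta=q\partial_q$. Since $\mathrm{ch}_2(\mu)=a^2-c|\mu|$, we have $C_{(2,\dots,2)}=(-\theta)^{\ell-1}u$.

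Define $\mathbf C_J$ from the $C_{J_I}$ as in §1.2. Set $s=1$, and let
$$Z_\beta[\mathrm{ch}_J]=\sum_{n_1,n_2}q^{\,n_1+n_2+(\beta,L-\beta)}\int_{X^{[n_1]}\times X^{[n_2]}}\mathrm{ch}_J(E_1\oplus E_2)\,\mathfrak e,\qquad Z_\beta=Z_\beta[1].$$
The integral is taken along the fibres, with values on $\mathrm{Div}_\beta\times X^\ell$.

**Proposition 3.1.** Each $C_J^{(d)}$ is a polynomial in $x,K,c$. With $x=\mathcal D$ and $m=1-L/2$,
$$Z_\beta[\mathrm{ch}_J]=Z_\beta\,\mathbf C_J,\qquad\theta\log Z_\beta=\tfrac14(L,L)-\pi_*u .\tag{1}$$

**Proof.** The integrals make sense for any smooth projective family of surfaces, connected or not, and any two line bundles. Insert $\exp\pi_*\sum t_j\mathrm{ch}_j$, where the $t_j$ are classes on the family multiplied by formal parameters. Divide by the term $n_1=n_2=0$, and call the result $\bar Z$.

By Grothendieck–Riemann–Roch and the recursion of [EGL], each coefficient of $\bar Z$ is a universal polynomial in the push-forwards of monomials in $\mathcal D,L,K,c,t_j$. The recursion uses only the incidence varieties $\mathbb P(\mathcal I_i)$, and it holds in Chow groups over a base [La].

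Replacing the family by $N$ disjoint copies multiplies $\log\bar Z$ and all these push-forwards by $N$. Hence only the linear part of the universal polynomial for $\log\bar Z$ contributes. So $\log\bar Z=\pi_*f(t)$ for a universal series $f$.

Apply this to $\mathbb P^2$ with a torus action. Take $t_j=\tau_j[o]$ for one fixed point $o$, at which the two line bundles have arbitrary weights. Localization gives
$$\frac{f(c\tau)-f(0)}c=\log\frac{\sum\mathsf w_\mu\exp\sum\tau_j\bigl(\mathrm{ch}_j(\mu)-\mathrm{ch}_j(\emptyset)\bigr)}{\sum\mathsf w_\mu}.$$
Thus the $C_J$ are the derivatives of $f(t)+\sum t_j\mathrm{ch}_j(\emptyset)$ at $t=0$, which proves the polynomiality. For the first identity, change the base to $X^\ell$ and use the $\ell$ diagonal sections as the classes $t_j$. The second follows from $\pi_*\mathrm{ch}_2=(L,L)/4-c_2$. ∎

### 3.2 The loop equation

Put
$$\psi(z)=\log\frac{(z-\varepsilon_1)(z-\varepsilon_2)}{z(z-K)}=\frac c{z^2}+\cdots,\qquad Y_\mu(z)=(z^2-a^2)\prod e^{\psi(z-\xi)} .$$
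Then $\log Y_\mu=2\log z-\sum(j-1)!\,\mathrm{ch}_j(\mu)z^{-j}$. So the $C_J$ are read off from
$$W_k(z_1,\dots,z_k)=c^{1-k}\,\mathrm{Cum}(\log Y(z_1),\dots,\log Y(z_k)).$$
Apart from the term $\log(z^2-m^2)$ of $W_1$, the coefficients of $W_k$ in $q,x,K,c$ are rational, with poles only at $z_i=\pm m$. Since the expansion of $\psi$ has no simple pole,
$$\operatorname*{Res}_{z=m}\bigl(W_1-\log(z^2-m^2)\bigr)dz=-x,\qquad\operatorname*{Res}_{z_1=m}W_k\,dz_1=0\quad(k\ge2).\tag{2}$$

Take auxiliary points $z_i$ and variables $\zeta_i$ with $\zeta_i^2=0$. Multiply $\mathsf w_\mu$ by $\exp\sum\zeta_i\log Y_\mu(z_i)/c$. This changes $W_k$ into
$$\mathbf W_k=\sum_I\zeta_I\,W_{k+|I|}(\,\cdot\,,z_I),$$
and $u$ into a series $\mathbf u$. The mean of $Y(z)^{\pm1}$ becomes
$$\mathsf E_\pm(z)=\exp\sum_{k\ge1}\frac{(\pm1)^kc^{k-1}}{k!}\mathbf W_k(z,\dots,z).$$
Put $\Psi=\sum\zeta_i\psi(z_i-z)/c$. Let $[\ ]_{\rm reg}$ denote removal of the polar parts at the points $z=z_i$.

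**Lemma 3.2** (cf. [N]). We have
$$\mathsf E_+(z+K)+\bigl[q(z-m)\,\mathsf E_-(z)\,e^{\Psi}\bigr]_{\rm reg}=(z+K)^2-\mathbf u.\tag{3}$$

**Proof.** The poles of $1/Y_\mu(z)$ are the weights of the addable boxes, and those of $Y_\mu(z+K)$ are the weights of the removable boxes. Let $\mu'$ be $\mu$ with a box $\xi$ added. The character of $T_{\mu'}-T_\mu$ is $e^\xi\mathrm{ch}(\mu)^\vee+e^{-\xi-K}\mathrm{ch}(\mu')$. Hence
$$\mathsf w_{\mu'}\operatorname*{Res}_{z=\xi}Y_{\mu'}(z+K)=-q(\xi-m)\,\mathsf w_\mu\operatorname*{Res}_{z=\xi}Y_\mu(z)^{-1}.$$
Adding the box multiplies the auxiliary factor by $e^{\Psi(\xi)}$. So the poles near $z=\pm m$ cancel in pairs, and the left side of (3) is a polynomial. Its expansion at infinity identifies it. ∎

### 3.3 Solution of the loop equation

Introduce parameters $b_1,b_2$, and put
$$\sigma=b_1+b_2,\quad\rho=b_1b_2,\quad\nu=b_1-b_2,\qquad q=-\rho\sigma,\quad m=\frac\sigma2+\frac\rho\sigma,$$
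$$z=w+\frac\rho w-\frac\sigma2,\qquad Y_0(w)=w(w-\sigma),\qquad\tilde Y_0(w)=Y_0(\rho/w),\qquad\Gamma=Y_0-\tilde Y_0 .$$
Direct calculation gives
$$Y_0\tilde Y_0=q(z-m),\qquad Y_0+\tilde Y_0=z^2-2\rho-\frac{\sigma^2}4,\qquad\frac{dz}\Gamma=\frac{dw}{(w-b_1)(w-b_2)} .$$
We expand in $q$ on the branch $b_1=2m+O(q)$, $b_2=O(q)$, $w=z+m+O(q)$.

Let $\mathcal R=\mathbb Q[b_1^{\pm1},b_2^{\pm1},\nu^{-1}]$. Let $\mathcal R_k$ be the ring obtained from $\mathcal R[w_1,\dots,w_k]$ by inverting all $w_i$, $w_i-b_1$, $w_i-b_2$ and $w_iw_j-\rho$, including $i=j$. Among these denominators, only $w_i-b_1$ produces a pole at $z_i=m$ in the $q$-expansion. Thus, for elements of $\mathcal R_k$, the residue at $z=m$ is the residue at $w=b_1$.

**Proposition 3.3.** We have $W_1^{(0)}=\log Y_0$, and every other $W_k^{(d)}$ lies in $\mathcal R_k[x,K,c]$. Hence $C_J^{(d)}\in\mathcal R[x,K,c]$, and it is homogeneous of degree $|J|-2(\ell-1)-d$ in $b_1,b_2$.

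**Proof.** By the *order* of a term we mean its total degree in $x,K,c,\zeta_i$, with $\deg\zeta_i=1$. In order zero, (2) and (3) have a unique solution, power by power in $q$. The function $Y_0$ is that solution, because the coefficients of $\log(Y_0/(z^2-m^2))$ are regular at $z=m$.

In order $e\ge1$, equation (3) reads
$$\Gamma\,\mathbf W_1^{[e]}+\mathbf u^{[e]}=S_e,\tag{4}$$
where $S_e$ involves only the $W_k^{(d)}$ with $d+k-1<e$. The term $S_e$ is built from these, from $z$, and from $Y_0,\tilde Y_0$. The operations used are products, derivatives in $z$, restrictions to diagonals, and $[\ ]_{\rm reg}$. The last produces divided differences, which are regular along $w=w_i$ and $w_i=w_j$. Since
$$z-z_i=(w-w_i)(ww_i-\rho)/ww_i,$$
all these operations preserve the rings $\mathcal R_k$.

Multiply (4) by $dz/\Gamma$ and take the residue at $w=b_1$. The form $dz/\Gamma$ has residue $1/\nu$, so (2) determines $\mathbf u^{[e]}$. Then (4) determines $\mathbf W_1^{[e]}$. Expansion at $w_i=\infty$ gives the last claim. ∎

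We define $C_J^\flat$ as the value of $C_J$ at $(b_1,b_2)=(1,-1)$. It is computed by the same recursion with $z=w-1/w$ and $Y_0=w^2$, and with $q(z-m)$ replaced by $1$.

### 3.4 Terms of low degree

The first steps of the recursion are
$$\Gamma W_1^{(1)}=K\partial_z\tilde Y_0-u^{(1)},\qquad W_2^{(0)}dz\,dz'=-\frac{\rho\,dw\,dw'}{(ww'-\rho)^2},$$
$$\Gamma W_1^{(2)}+\tfrac12(Y_0+\tilde Y_0)\bigl((W_1^{(1)})^2+cW_2^{(0)}(z,z)\bigr)+K\partial_z(Y_0W_1^{(1)})+\tfrac12K^2\partial_z^2Y_0=K^2-u^{(2)} .$$
Taking residues gives
$$u^{(0)}=2\rho+\tfrac14\sigma^2,\qquad u^{(1)}=\nu\bar x+\tfrac12\sigma K,$$
$$\nu^4u^{(2)}=(\sigma^4+4\sigma^2\rho-2\rho^2)\bar x^2+\sigma\nu(\sigma^2+2\rho)K\bar x+\tfrac14(\sigma^4-2\rho^2)K^2-\rho^2c .$$
At fixed $m$,
$$\theta\log\rho=\frac{\sigma^2-2\rho}{\nu^2},\quad\theta\log\sigma=-\frac{2\rho}{\nu^2},\quad\theta\log\frac{b_1}{b_2}=-\frac{\sigma(\sigma^2+2\rho)}{\nu^3},\quad\theta\log\nu=-\frac{4\rho(\sigma^2-\rho)}{\nu^4}.\tag{5}$$
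Thus $\theta$ is a derivation of $\mathcal R$ of degree zero. So is $m\partial_m=b_1\partial_{b_1}+b_2\partial_{b_2}-3\theta$.

We parametrize the curve $m=1$ by $y=\rho/\sigma$:
$$b_{1,2}=1-y\pm\sqrt{(1-y)(1-3y)},\qquad q=-4y(1-y)^2,\qquad U:=u^{(0)}=(1-y)(1+3y).$$

**Lemma 3.4.** The component of $Z_\beta$ of codimension zero is the following function on $m=1$, where $d=d(\beta)$:
$$Z_\beta^0=(-1)^{(\beta,K)+d}\,\sigma^{\chi_L}\,b_1^{(L-K,K-\beta)}\,b_2^{(L-K,\beta)}\,\rho^{-2d}\,\nu^{(K,K)-\chi+5d}.\tag{6}$$
Each $Z_\beta[\mathrm{ch}_J]$ converges near $y=0$ and continues analytically along every path in $\mathbb C\setminus\{0,\frac13,1\}$.

**Proof.** By (1),
$$\theta\log Z_\beta^0=\tfrac14(L,L)-\pi_*\bigl(\tfrac18L^2\partial_m^2u^{(0)}-\tfrac12L\,\partial_mu^{(1)}+u^{(2)}\bigr).$$
Here $\partial_m^2u^{(0)}=2\sigma^2/\nu^2$ and $\partial_mu^{(1)}=2\sigma(\sigma^2+2\rho)\bar x/\nu^3+\sigma^2K/\nu^2$. By (5) and Noether's formula, the right side of (6) has the same logarithmic derivative. The leading term of $Z_\beta^0$ is
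$$2^{\chi(2\beta-L)}(-2)^{\chi(L-2\beta)-\chi(L-\beta)}q^{(\beta,L-\beta)} .$$
This agrees with (6), since $b_1\to2$ and $b_2\sim-q/4$.

By (1), the coefficients of the nilpotent class $\log(Z_\beta/Z_\beta^0)$ are primitives of forms in $\mathcal R\,dq/q$. The last claim follows. ∎

### 3.5 The scaling limit at $\nu=0$

Let $z=\tau^2$ and $\eta_0=-\tau(\tau^2-t^2)$. Consider the equation
$$\eta^2+K\partial_z\eta+c\,\eta_2(z,z)-\sum_i\zeta_i\,\partial_{z_i}\frac{\eta(z)-\eta(z_i)}{z-z_i}=\eta_0^2+\mathbf v,\qquad\operatorname*{Res}_{\tau=t}\eta\,dz=-x.\tag{7}$$
Here $\eta=\eta_0+\cdots$ and $\eta_2$ are related in the same way as $\mathbf W_1$ and $\mathbf W_2$, and $\mathbf v$ is independent of $z$. As in §3.3, this determines $\eta$ and $\mathbf v$ order by order. For $d\ge1$, define $v_d$ as the degree $d$ part of $\mathbf v$ at $t=\frac12$ and $\zeta=0$. Put $v_0=1/864$.

**Proposition 3.5.** Put $g=\nu^4\rho^{-8/5}$ and $u^{\rm reg}=\frac89m^2-\frac{3q}{4m}+\frac23mK$. As $\nu\to0$ with $\rho$ tending to a positive number,
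$$u-u^{\rm reg}=\rho^{2/5}\sum_{d\ge0}\bigl(v_d+O(\nu)\bigr)g^{(6-5d)/4}.$$

**Proof.** For $d=0$ this is a direct expansion of $u^{(0)}$. In general, use homogeneity to set $b_1=e^t$, $b_2=e^{-t}$, $w=e^\tau$ and $w_i=e^{\tau_i}$. Give $t,\tau,\tau_i$ weight $1$, and give $x,K,c,\zeta_i$ the weights $5,5,10,7$. The derivative $\partial_z$ lowers weights by $2$.

The function $R(z)=\sqrt{q(z-m)}$ is holomorphic in $(z,t^2)$ near $(1,0)$. At that point $R=1$ and $R'=-1$. Put $\eta=\mathbf W_1-\log(-R)$ and $\eta_k=\mathbf W_k$ for $k\ge2$. Since $\Gamma=2\tau(\tau^2-t^2)+\cdots$, the order zero part of $\eta$ begins with $\eta_0$.

We show by induction on the order that $\eta$ has weight at least $3$. This implies that $c^{k-1}\eta_k$ has weight at least $3k$.

The series $\Psi$ has weight at least $3$. The difference $[Re^\Psi]_{\rm reg}-R$ consists of divided differences of $R$ multiplied by at least one $\zeta_i$, so it has weight at least $7$. Expand (3), subtract its part of order zero, and discard the terms of weight at least $7$. The result is (7), with $\mathbf v=\mathbf u-u^{(0)}-K$.

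Thus, after removing this multiple of $K$, the right side of (4) has weight at least $6$. The residue at $\tau=t$ respects weights, and $\Gamma$ has weight $3$. So $\mathbf v$ has weight at least $6$, and $\eta$ has weight at least $3$. The leading parts solve (7). Since $\nu=2t+\cdots$, we get $u^{(d)}-(u^{\rm reg})^{(d)}=(v_d+O(\nu))\nu^{6-5d}$. ∎

**Lemma 3.6.** We have $v_d(K-x,K,c)=(-1)^dv_d(x,K,c)$.

**Proof.** First we show by induction that, for $k\ge2$, the rational form $W_k\,dz_i$ is exact in each variable. In the part of $S_e$ containing $\zeta_1$, the variable $z_1$ occurs either in an earlier $W_k$ or through $\psi(z_1-z)$. Both are derivatives in $z_1$, so this part of $S_e\,dz_1$ is exact. Taking the residue at $w=b_1$ and using (4), we see that the same holds for $\mathbf u^{[e]}$ and $\mathbf W_1^{[e]}$. The claim follows by the symmetry of $W_k$.

Now $\theta W_1(z)$ is the coefficient of $z_1^{-2}$ in $W_2(z,z_1)$. Hence the residue of $W_1^{(d)}dz$ at $w=b_2$ is independent of $q$, and is bounded as $\nu\to0$. For $d\ge2$, the coefficient of $\nu^{5-5d}$ in it is therefore zero.

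So the solution of (7) has no residue at $\tau=-t$, except for the term of degree one in $x,K$. That residue is $x-K$, by direct calculation. Thus the solution for $(t,x)$ is also the solution for $(-t,K-x)$. The degree $d$ part of $\mathbf v$ at $\zeta=0$ is $(2t)^{6-5d}v_d$, and the lemma follows. ∎

## 4 Rationality

### 4.1 Statement

Fix $L,n,J$ and a codimension $k$. For $h\in\mathbb Z$, let $A_h$ be the codimension $k$ component of
$$q^{-n_h}\sum_{\beta\in\mathfrak B}\bigl\langle Z_\beta[\mathrm{ch}_J]\bigr\rangle_\beta,$$
formed with $L_h$ in place of $L$. It is a Laurent series in $y$ with values in a finite-dimensional subspace of $\bar A(X^\ell)$.

**Proposition 4.1.** For $h\gg0$, the series $A_h$ is a rational function of $y$. It vanishes at infinity and has poles only at $y=0,\frac13,1$. Moreover, for every $f\in\mathbb C[q^{\pm1}]$,
$$\operatorname*{Res}_{y=1/3}f(q)\,A_h\,dq=0 .$$

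In the proof, $e_0$ and the $\gamma_i$ denote constants independent of $h$.

### 4.2 Step 1: the Bogomolov inequality

Put $\hat u=\pi_*(H^2\mathrm{ch}_2)/(H,H)$. For a polynomial $f$, let $A_h[f(\hat u,q)]$ be the series with the additional insertion $f(\hat u,q)$. We claim that, for $h\gg0$,
$$\operatorname*{Res}_{y=0}A_h[q^e\hat u^i]\,\frac{dq}q=0\qquad\text{if }e\ge e_0\text{ and }3e+2i\le N_h-\gamma_1.\tag{8}$$

The residue is the part with $c_2=n_h-e$. Choose $e_0\ge1$ with $4(n-e_0)<(L,L)$. Then $P(L_h,n_h-e)$ is empty by the Bogomolov inequality. Its expected relative dimension is $\mathrm{vd}+\chi_h-1-3e$. So the codimension $k$ component in Proposition 2.1 is the one with
$$j=\mathrm{vd}+\chi_h-1-3e+k-|J|-2i=N_h-3e-2i+\mathrm{const}.$$
This is nonnegative in the range of (8).

For $h\gg0$, every $\beta\in\mathfrak B$ has $2(\beta,H)<(L_h,H)$, so it occurs in the sum of Proposition 2.1. The other $\beta$ contribute zero by Lemma 2.2. This proves (8).

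### 4.3 Step 2: a long gap

By Proposition 3.1, inserting $e^{\lambda\hat u}$ produces a factor $e^{\lambda U}$, together with corrections of positive codimension. In these corrections the power of $\lambda$ is bounded in terms of the codimension. Hence
$$A_h[f(\hat u,q)]=\sum_{i=0}^{r}(\partial_U^if)(U,q)\,A_{h,i},\qquad A_{h,0}=A_h,$$
with $r$ independent of $h$.

The element $U$ generates the cubic extension $\mathbb Q(y)/\mathbb Q(q)$, and this extension is separable. Therefore $U+\epsilon$ generates $\mathbb Q(y)[\epsilon]/(\epsilon^{r+1})$ over $\mathbb Q(q)$. Clearing denominators, we find polynomials $f_0,f_1,f_2$ and $p\neq0$ such that
$$f_i(U+\epsilon,q)\equiv p(q)\,y^i\pmod{\epsilon^{r+1}} .$$
Then $A_h[f_i]=p(q)y^iA_h$.

Since $q$ is a cubic polynomial in $y$, the products $q^ey^i$ with $i\le2$ form a basis of $\mathbb Q[y]$ compatible with degrees. Put $\Pi(y)=q^{e_0-1}p(q)\,dq/dy$. By (8),
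$$\operatorname*{Res}_{y=0}y^l\,\Pi A_h\,dy=0\qquad(0\le l\le N_h-\gamma_2).$$
Set $\Omega_h=(-1)^{n_h}y^{N_h}A_h$. We have shown that, for $h\gg0$,
$$[y^i]\,\Pi\Omega_h=0\qquad(\gamma_2\le i<N_h).\tag{9}$$

### 4.4 Step 3: varying the twist

By (6), replacing $(L,n)$ with $(L_h,n_h)$ multiplies $q^{-n}Z_\beta^0$ by
$$(-1)^{n_h-n}\,y^{-N_h}\,(b_2/b_1)^{h(H,2\beta-K)} .$$
The remaining factors $Z_\beta/Z_\beta^0$ and $\mathbf C_J$ depend polynomially on $h$, with bounded degree. This follows from (1), together with Grothendieck–Riemann–Roch for the leading coefficient in $q$. Hence $\Omega_h$ is a finite sum of terms
$$(\text{polynomial in }h)\cdot(b_2/b_1)^{hj},\qquad j\in\mathbb Z .$$

We have $b_1/b_2+b_2/b_1=2/y-4$. So the sequence $\Omega_h$ satisfies a linear recurrence with coefficients in $\mathbb Z[1/y]$, whose first and last coefficients are $1$. Fix $h_0$ and run the recurrence backwards from $h$. This gives
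$$\Omega_{h_0}=\sum_{i=0}^{\gamma_3}R_{h,i}(1/y)\,\Omega_{h+i},\qquad\deg R_{h,i}=O(h).$$
The gap in (9) grows quadratically in $h$. Letting $h\to\infty$, we obtain $[y^i]\,\Pi\Omega_{h_0}=0$ for every $i\ge\gamma_2$.

Thus each $\Pi\Omega_h$ is a Laurent polynomial of degree less than $\gamma_2$. It follows that $A_h$ is rational and vanishes at infinity to order at least $N_h-\gamma_2$. Away from $y=0$, its pole orders are bounded independently of $h$. By Lemma 3.4, its poles lie in $\{0,\frac13,1\}$.

Finally, let $q_0=-16/27$ be the value of $q$ at $y=\frac13$. The residue there depends only on a jet of $f$ at $q_0$ of bounded order. So we may assume that $f$ is a polynomial of bounded degree, divisible by a fixed high power of $q$. Then $fA_h\,dq$ is regular at $y=1$, and also at infinity for $h\gg0$. Its residue at $y=0$ vanishes by (8). The residue theorem finishes the proof of Proposition 4.1. ∎

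## 5 Proof of the Theorems

### 5.1 Proof of Theorem 1.3

Take $k=|J|-\mathrm{vd}$ and $h\gg0$. By Proposition 2.1, Lemma 2.2 and Proposition 4.1,
$$D_J=(-1)^{\chi_h-1}\operatorname*{Res}_{y=0}A_h\frac{dq}q=(-1)^{\chi_h}\operatorname*{Res}_{y=1}A_h\frac{dq}q .\tag{10}$$

Continue every term of $A_h$ along one path towards $y=1$, and use $b=b_1\to0$ as the local parameter. Up to factors $1+O(b)$,
$$b_2=-b,\qquad\nu=2b,\qquad\rho=\sigma=-b^2,\qquad q=-b^4,\qquad\theta=\tfrac14b\,\partial_b .$$
By (6),
$$q^{-n_h}Z_\beta^0=(-1)^{\chi_h+(L,\beta)}\,2^{(K,K)-\chi}(-32)^{d(\beta)}\,b^{\,d(\beta)-\mathrm{vd}}\,(1+O(b)).$$

By Proposition 3.3, for a tuple $J'$ of length $\ell'$, the part of $C_{J'}$ of degree $d$ in $\mathcal D,K,c,L_h$ is
$$b^{\,|J'|-2(\ell'-1)-d}\bigl(C_{J'}^{\flat\,(d)}+O(b)\bigr).$$
The terms containing $L_h$ belong to the error. Indeed, each factor $L_h$ raises $d$ by one, whereas $m\partial_m$ preserves the degree in $b_1,b_2$.

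Integrating (1), we find that the codimension $i\ge1$ part of $\log(Z_\beta/Z_\beta^0)$ is
$$b^{-i}\Bigl(\frac4i\,\pi_*C_{(2)}^{\flat\,(i+2)}+o(1)\Bigr)=b^{-i}\bigl(\pi_*F^{(i+2)}+o(1)\bigr).$$
The constants of integration, and any logarithms, are absorbed in the error.

The codimension $k$ part of $\langle\ \rangle_\beta$ uses classes of degree $k+d(\beta)$. The total power of $b$ is therefore
$$d(\beta)-\mathrm{vd}+|J|-k-d(\beta)=0 .$$
So $A_h$ is regular at $y=1$, and $2(-1)^{\chi_h}A_h(1)$ is the expression in the theorem. The form $dq/q$ has residue $2$ at $y=1$, so (10) gives the result. ∎

### 5.2 Proof of Theorem 1.4

Choose any $L,n$, and take $h\gg0$. Let $y$ increase from $0$ to $\frac13$. Then $b_1,b_2\to\frac23$, and $g=\nu^4\rho^{-8/5}\to0$. By (5), $\theta g$ tends to $\theta_0=-48(4/9)^{2/5}$. Thus $g$ is asymptotic to a nonzero multiple of $q-q_0$.

By (1), inserting $\exp(-\pi_*(\alpha\,\mathrm{ch}_2)/\theta_0)$ multiplies $Z_\beta$ by
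$$\exp\Bigl(-\pi_*\sum_{l\ge1}\frac{(\alpha/\theta_0)^l}{l!}\,\theta^{l-1}u\Bigr).$$
The contribution of $u^{\rm reg}$ to this factor is independent of $\beta$, and its coefficients in $\lambda$ are polynomials in $q$. Divide by that contribution, multiply by $q^{-n_h}$, and sum over $\beta$. Call the result $\mathcal A$. By Proposition 4.1, each coefficient of $\mathcal A$ in $\lambda$ is rational in $y$ for $h\gg0$, and satisfies
$$\operatorname*{Res}_{y=1/3}(q-q_0)^{i-1}\mathcal A\,dq=0\qquad(i\ge1).\tag{11}$$

We now find the leading terms. By Proposition 3.5, each component of $u-u^{\rm reg}$ is asymptotic to the corresponding component of $-\theta_0\partial_gG$. Raising the degree in $x,K,c$ by one costs a factor $\nu^{-5}$, while $\partial_m$ costs only $\nu^{-4}$. So the terms containing $L_h$ are of lower order.

By (6), there is a constant $\gamma\ne0$, independent of $\beta$, such that
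$$q^{-n_h}Z_\beta^0\sim\gamma\,(-1)^{(\beta,K)+d(\beta)}\,g^{((K,K)-\chi+5d(\beta))/4}.$$
Integrating (1) shows that $\log(Z_\beta/Z_\beta^0)$ has leading part $\pi_*\sum_{d\ge3}G^{(d)}(g)$ in each codimension. The exponent of the insertion has leading part $\pi_*(G(g+\alpha)-G(g))$.

Fix a codimension $k$ and a monomial $\prod\lambda_i^{l_i}$. The corresponding coefficient in Theorem 1.4 is a single power $\mathsf R\,g^{\mathsf e}$, where $\mathsf R\in A^k(B)$ and
$$4\mathsf e=(K,K)-\chi-5k+\sum l_i(5\deg\alpha_i-4).$$
We have shown that the same coefficient of $\mathcal A$ is $\gamma\,g^{\mathsf e}(\mathsf R+o(1))$. If $\mathsf e=-i$ is a negative integer, the residue in (11) is a nonzero multiple of $\mathsf R$. Hence $\mathsf R=0$. ∎

### 5.3 Proof of Corollary 1.5

By Lemma 2.2, a contributing component contains a divisor $D$ such that $K-D$ is linearly equivalent to an effective divisor $D'$. If both are nonzero, then $-d(\beta)=(D,D')/2>k$. Such a component contributes only in codimension greater than $k$.

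Since $H^1(\mathcal O)=0$, the remaining components are $\mathrm{Div}_0=B$ and the projective bundle $\mathrm{Div}_K$ of lines in $V=\pi_*K$. On the latter, $\mathcal D=K+c_1(\mathcal O(1))$, and the obstruction bundle is the kernel of $V^\vee\to\mathcal O(1)$. Its Euler class has degree $(-1)^{p_g-1}=(-1)^\chi$ on the fibres. The product of this Euler class with $c_1(\mathcal O(1))$ is $c_{p_g}(V^\vee)$, which contributes zero in $\bar A$. So the series in Theorem 1.4 reduces to
$$e^{\pi_*G(g+\alpha)}\big|_{x=0}+(-1)^{(K,K)+\chi}\,e^{\pi_*G(g+\alpha)}\big|_{x=K}.$$
By Lemma 3.6, the second term is obtained from the first by the substitution $g^{1/4}\mapsto-g^{1/4}$. The two terms therefore have the same coefficients at integral powers of $g$, and the first claim follows. Setting $\alpha=0$ gives the second. ∎
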